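\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathcal K}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Vol}{Vol}

\title{The Most Symmetric Projective Varieties of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

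\begin{document}

\begin{abstract}
We prove that the linear automorphism group of an irreducible complex
projective variety of dimension $n$ and sufficiently large degree $d$ has at
most $(n+2)!\,d^{n+1}$ components. The codimension and the singularities are
arbitrary. Equality holds only for the Fermat hypersurface and, when $n=1$,
for one elliptic normal curve. We also obtain an optimal quadratic bound in
terms of the degree and sectional genus, and a form of Jordan's theorem that
does not involve the ambient dimension.
\end{abstract}

\maketitle

Fix positive integers $n$ and $d$. Our subject is the following question.

\begin{question}\label{q}
How many linear automorphisms can an irreducible complex projective variety of
dimension $n$ and degree $d$ have?
\end{question}

We may assume that the variety $X$ spans its ambient space $\PP^N$. Let
$\Lin(X)\subset\PGL_{N+1}(\C)$ be the subgroup preserving $X$. This group can
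be infinite, so we measure it by its number of connected components,
\[
\gamma(X):=|\pi_0(\Lin(X))|.
\]

For smooth hypersurfaces, Question \ref{q} was settled by Esser--Li \cite{EL}
and Yang--Yu--Zhu \cite{YYZ}: for $d\ge3$ the Fermat hypersurface has the
largest group, outside finitely many pairs $(n,d)$. Both proofs rest on bounds
for finite subgroups of $\GL_{n+2}(\C)$. In general $N$ can be as large as
$n+d-1$, and the corresponding bounds for $\GL_{N+1}(\C)$ grow factorially in
$d$. We show that in large degree the answer is nevertheless the same.

\begin{theorem}\label{main}
For each $n\ge1$ there is an integer $d_0(n)$ with the following property.
Every irreducible complex projective variety $X$ of dimension $n$ and degree
$d\ge d_0(n)$ satisfies
\[
\gamma(X)\le (n+2)!\,d^{n+1}.
\]
Equality holds exactly when $X$ is projectively equivalent to
\begin{enumerate}
\item the Fermat hypersurface of degree $d$ in $\PP^{n+1}$, or
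\item for $n=1$, the elliptic normal curve in $\PP^{d-1}$ with $j$-invariant $0$.
\end{enumerate}
Moreover, there is a constant $C_n$ such that $\gamma(X)\le C_nd^{n+1}$ for
all $d\geq 1$.
\end{theorem}

Theorem \ref{full} is a more precise version, which also describes the
varieties that come within a small power of $d$ of the maximum. The proof of
Theorem \ref{main} uses neither the classification of finite simple groups nor
the minimal model program. The resulting $d_0(n)$ is very large, and we do not
determine the exceptions below it.

\textit{Outline.} Section \ref{s1} collects facts about linear groups, Hilbert
functions and polytopes. Section \ref{s2} reviews earlier work and states the
results in full. In Section \ref{s3} we prove upper bounds that are independent
of $N$. Section \ref{s4} shows that a nearly extremal variety is a hypersurface
in a toric variety and deduces the sharp bound.

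\section{Preliminaries}\label{s1}

Varieties are irreducible and defined over $\C$. Throughout, $X\subset\PP(V)$
is a nondegenerate variety of dimension $n\ge1$ and degree $d$, and
$\hat X\subset V$ is its cone. We write $a\lesssim b$ if $a\le Cb$ for a
constant $C$ depending only on $n$ and on auxiliary parameters such as
$\varepsilon$. The constant never depends on $\dim V$. ``For large $d$'' is
understood in the same way.

\subsection{Linear Groups}

Every complex linear algebraic group has a finite subgroup meeting all of its
components \cite[Lemme 5.11]{BS}. Jordan's theorem says that a finite subgroup
of $\GL_b(\C)$ has an abelian subgroup of index bounded in terms of $b$. We need
the following variant.

\begin{lemma}\label{jordan}
A finite subgroup of a connected reductive group $H$ has a subgroup that lies
in a torus of $H$ and whose index is bounded in terms of $\dim H$.
\end{lemma}

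\begin{proof}
The preimage of a maximal torus of the adjoint group is a torus, so we may
assume that $H$ is adjoint. Jordan's theorem, applied to the adjoint
representation, gives an abelian subgroup of bounded index. A finite abelian
subgroup normalizes a maximal torus \cite[II.5.16]{SS}, and so meets that torus
in a subgroup of index at most the order of the Weyl group.
\end{proof}

Let $G\subset\PGL(V)$ be finite. Its preimage in $\SL(V)$ preserves a positive
definite Hermitian form, which gives an antilinear equivariant bijection
$V\to V^*$. For a variety $Y\subset\PP(V)$, we denote its image by
$Y^\dagger\subset\PP(V^*)$. This variety is isomorphic to the complex conjugate
of $Y$. A map $\phi\in\GL(V)$ preserves $Y^\dagger$ if and only if its adjoint
$\phi^*$ preserves $Y$. In particular, $Y$ and $Y^\dagger$ have the same
stabilizer in $G$.

\subsection{Degrees and Hilbert Functions}

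Let $g$ be the geometric genus of a general curve section of $X$, and put
\[
v(X):=\frac{(d+g)^n}{d^{\,n-1}}.
\]
Since $d+g\le d^2$, we have $d\le v(X)\le d^{n+1}$.

We use B\'ezout's inequality in the following form: the number of irreducible
components of the intersection of a variety with some hypersurfaces is at most
the product of all the degrees \cite[Example 12.3.1]{FuI}.

Write $I_s(Y)$ for the space of forms of degree $s$ vanishing on $Y$, and $h_Y$
for the Hilbert function. If $Y$ is a variety of dimension $k$ and degree
$\delta$, then
\begin{equation}\label{hilb}
\sum_{j=0}^{\min(\delta-1,\,s)}\binom{s-j+k}{k}\ \le\ h_Y(s)\ \le\
\delta\binom{s+k}{k}.
\end{equation}
The upper bound is due to Chardin \cite{Ch}. The lower bound comes from a
general projection to $\PP^{k+1}$. Such projections also show that $Y$ is the
zero set of $I_\delta(Y)$.

For $s\ge1$, let $B_s$ be the zero set of $I_s(X)$. These sets are
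$\Lin(X)$-invariant and decrease with $s$. Note that
\begin{equation}\label{same}
X\subset W\subset B_s\quad\Longrightarrow\quad I_j(W)=I_j(X)
\text{ for all } j\le s.
\end{equation}
Define
\[
e:=\min\{s: X\text{ is an irreducible component of }B_s\},\qquad \rho:=d/e.
\]
Thus $e\le d$ and $\rho\ge1$.

The next lemma is a case of the results of Chardin--Philippon \cite{CP}. We
include the classical argument.

\begin{lemma}\label{interp}
Let $\Gamma\subset\C^m$ consist of isolated common zeros of some polynomials of
degree at most $s$. Then $\Gamma$ imposes independent conditions on polynomials
of degree at most $m(s-1)$.
\end{lemma}

\begin{proof}
Taking general linear combinations, we may assume that there are $m$ equations
$f=(f_1,\dots,f_m)$. Write $f_i(x)-f_i(z)=\sum_ja_{ij}(x,z)(x_j-z_j)$ with
$\deg a_{ij}\le s-1$, and let $b=\det(a_{ij})$. Then $b(z,z)$ is the Jacobian
of $f$, and $b(x,z)=0$ whenever $x\ne z$ and $f(x)=f(z)$.

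Fix $p\in\Gamma$. For small general $w\in\C^m$, put
$P_w(x)=\sum_z b(x,z)/b(z,z)$, where $z$ runs over the points of $f^{-1}(w)$
near $p$. This polynomial has degree at most $m(s-1)$. It equals $1$ at these
points and $0$ at the other points of $f^{-1}(w)$. The sum is a residue
integral over a cycle independent of $w$ \cite[\S5.1]{GH}, so $P_w$ has a limit
as $w\to0$. Every point of $\Gamma$ is a limit of points of $f^{-1}(w)$. Hence
the limit polynomial is $1$ at $p$ and $0$ on the rest of $\Gamma$.
\end{proof}

\subsection{Polytopes}

For a lattice $\Lambda$ of rank $k$, let $\Vol_\Lambda$ be the volume that gives
a unimodular simplex volume $1$.

\begin{lemma}\label{flags}
A $k$-dimensional polytope $P$ with vertices in a translate of $\Lambda$ has at
most $(k+1)!\Vol_\Lambda(P)$ complete flags of faces.
\end{lemma}

\begin{proof}
Triangulate $P$ using its vertices. There are at most $\Vol_\Lambda(P)$ maximal
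simplices, each with $(k+1)!$ complete flags. Given a flag
$F_0\subset\dots\subset F_k$ of $P$, choose successively simplices
$\sigma_0\subset\dots\subset\sigma_k$ of the triangulation with
$\sigma_i\subset F_i$ and $\dim\sigma_i=i$. The affine spans of the $\sigma_i$
recover the $F_i$.
\end{proof}

\section{Background and Main Results}\label{s2}

We begin with the two extremal examples.

\begin{example}\label{fermat}
For $d\ge3$, the linear automorphisms of $\{x_0^d+\dots+x_{n+1}^d=0\}$ are
generated by coordinate permutations and multiplications by $d$th roots of
unity (see \cite{EL}). There are $(n+2)!\,d^{n+1}$ of them.
\end{example}

\begin{example}\label{elliptic}
Let $X$ be a curve of geometric genus one, with normalization $E$ and
hyperplane bundle $L$. Then $\Lin(X)$ embeds in the group of automorphisms of
$E$ that preserve the class of $L$. The translations in that group are the
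$d^2$ points of $E[d]$, and they form a subgroup of index at most $6$. So
$\gamma(X)\le6d^2$.

Equality forces $j(E)=0$. It also forces the linear system to be complete,
because the theta group acts irreducibly on $H^0(E,L)$. Conversely, these two
conditions give equality, since $L\cong\mathcal O(dp)$ for some $p\in E$.
\end{example}

Howard and Sommese \cite{HS} proved the bound $C_nd^{n+1}$ for smooth
hypersurfaces, and the sharp constants were found in \cite{EL,YYZ}. In higher
codimension, Catanese--Schneider \cite{CS} gave polynomial bounds for abelian
groups. Xiao \cite{Xi} showed that, when $X$ has nonnegative Kodaira dimension,
such bounds improve as the ambient dimension grows. Szab\'o \cite{Sz} obtained
polynomial bounds without commutativity, with a very large exponent depending
on $n$.

For $X$ of general type, the theorem of Hacon--McKernan--Xu \cite{HMX} bounds
$|\Aut(X)|$ by a constant times the canonical volume. This gives
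$\gamma(X)\le C_nd^{n+1}$ in that case, with an unspecified constant. To our
knowledge, the exponent $n+1$ was not known for arbitrary varieties, nor the
sharp constant for arbitrary smooth ones.

In the next statement, a \emph{toric variety} is the closure of an orbit of a
subtorus of $\PGL(V)$.

\begin{theorem}\label{full}
Let $d$ be large, and suppose that $X$ is not a curve of geometric genus one.
If $\gamma(X)\ge d^{\,n+9/10}$, then $X$ lies on a $\Lin(X)$-invariant toric
variety $W$ of dimension $n+1$ and degree $\delta\le d^{1/8}$, and
\begin{equation}\label{sharp}
\gamma(X)\le\frac{(n+2)!\,d^{n+1}}{\delta^{\,n}}.
\end{equation}
If $\delta=1$ and equality holds, then $X$ is projectively equivalent to the
Fermat hypersurface.
\end{theorem}

The proof passes through two bounds that hold in every degree.

\begin{theorem}\label{general}
Let $X$ be any projective variety of dimension $n$ and degree $d$, and let
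$\varepsilon>0$.
\begin{enumerate}
\item $\gamma(X)\le C(n)\,v(X)^2$.
\item Every finite subgroup of $\Lin(X)$ has an abelian subgroup of index at
most $C(n,\varepsilon)\,d^{2+\varepsilon}$.
\end{enumerate}
\end{theorem}

Collins' form of Jordan's theorem gives a complement at the opposite end of the
range of degrees.

\begin{proposition}\label{small}
If $X$ has codimension at least $2$, $n\ge68$, and $d\le n/(2\log 2n)$, then
$\gamma(X)<(n+2)!\,d^{n+1}$.
\end{proposition}

\begin{remark}
\begin{enumerate}
\item In Theorem \ref{full}, $\delta$ is at least the codimension $c$ of $X$,
because $W$ is nondegenerate. So codimension $c$ costs a factor of at least
$c^n$ in \eqref{sharp}.
\item The bound \eqref{sharp} is attained with $\delta=j^{n+1}$ by the $j$th
Veronese image of a Fermat hypersurface whose degree is a large multiple of $j$.
\item The exponent $2$ in Theorem \ref{general}(1) is optimal in every
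dimension. A linearly normal abelian variety has $v(X)\lesssim d$ and is
preserved by $(d/n!)^2$ translations.
\item When $X$ is linearly normal and every automorphism preserves the
hyperplane class, $\Lin(X)=\Aut(X)$. For instance, Theorem \ref{main} applies to
the full automorphism groups of smooth complete intersections of dimension at
least $3$.
\item Irreducibility is essential. A cone over $d$ general points of
$\PP^{d-2}$ has a linear automorphism group with $d!$ components.
\end{enumerate}
\end{remark}

\section{Bounding the Number of Components}\label{s3}

A finite group preserving $X$ also preserves varieties in the dual space. We
first bound any group that preserves one variety on each side, and then look
for a dual partner of $X$ that is as simple as possible.

\subsection{An Upper Bound for Dual Pairs}

\begin{theorem}\label{pair}
Let $X\subset\PP(V)$ and $Y\subset\PP(V^*)$ be nondegenerate varieties of
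positive dimensions $n$ and $k$. Let $H\subset\PGL(V)$ be the subgroup
preserving both. Then
\[
\dim H\lesssim1\qquad\text{and}\qquad|\pi_0(H)|\lesssim v(X)\,v(Y),
\]
with constants depending only on $n$ and $k$.
\end{theorem}

The idea is that the pairing of $X$ with $Y$ determines $H$ locally, and that a
jet of bounded order suffices. The first point is an infinitesimal form of
Calabi's rigidity theorem \cite{Ca}. The second adapts the stabilization
argument for Killing fields of Nomizu \cite{No} and Gromov \cite{Gr}.

Choose general linear forms $y_0,\dots,y_n$ on $V$. Let $U\subset X$ be a smooth
dense open set on which $y_0\ne0$ and the functions $t_i=y_i/y_0$ are \'etale
coordinates. Let $p\colon U\to V$ be the lift with $y_0(p)=1$. Define $U'$,
$u_1,\dots,u_k$ and $q\colon U'\to V^*$ likewise for $Y$, and set
\[
\Theta(t,u)=\langle p(t),q(u)\rangle .
\]
The tangent space $\mathcal T_t$ of $\hat X$ at $p(t)$ has basis
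$p,\partial_1p,\dots,\partial_np$. Thus $\ba\mapsto\ba p$ identifies first-order
operators $\ba=a_0(t)+\sum a_i(t)\partial/\partial t_i$ with sections of
$\mathcal T$. We write $\bb$ for such an operator in the variables $u$.

The span of the derivatives of order at most $j$ of a holomorphic
vector-valued function, at a general point, grows strictly with $j$ until it
equals the span of the image. Apply this to $u\mapsto q(u)|_{\mathcal T_t}$.
Since $Y$ is nondegenerate, at a general point $(t,u)$ we get:
\begin{equation}\label{nondeg}
\text{the functionals }\partial^\beta q(u),\ |\beta|\le n,\text{ span }
\mathcal T_t^*.
\end{equation}
The same holds with $X$ and $Y$ exchanged. Put $\mu=\max(n,k)$.

Let $\KK_\ell(t,u)$ be the space of pairs, consisting of an $\ell$-jet of $\ba$
at $t$ and an $\ell$-jet of $\bb$ at $u$, such that
\[
E_{\alpha\beta}:=\partial_t^\alpha\partial_u^\beta(\ba+\bb)\Theta(t,u)=0
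\qquad\text{for all }|\alpha|,|\beta|\le\ell .
\]
Let $\hat H\subset\GL(V)$ be the preimage of $H$. It has the same number of
components as $H$.

\begin{lemma}\label{killing}
There is an integer $\ell>\mu$, bounded in terms of $n$ and $k$, such that
$\dim\KK_\ell\le\dim\hat H$ at a general point of $U\times U'$.
\end{lemma}

\begin{proof}
Let $\ell\ge\mu$. Suppose that an element of $\KK_\ell$ has zero $\mu$-jet. The
equations with $|\beta|\le n$ then say that the functions
$\langle\ba p(\cdot),\partial^\beta q(u)\rangle$ have zero $\ell$-jet at $t$. By
\eqref{nondeg}, the $\ell$-jet of $\ba$ vanishes. The same argument applies to
$\bb$. Hence, at a general point, the truncation maps form a chain of injections
\[
\cdots\hookrightarrow\KK_{\mu+2}\hookrightarrow\KK_{\mu+1}\hookrightarrow\KK_\mu .
\]
Since $\dim\KK_\mu\lesssim1$, there is a bounded $\ell>\mu$ for which
$\KK_{\ell+1}\to\KK_\ell$ is generically bijective. We work on a small general
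polydisc, over which $\KK_{\ell-1}$, $\KK_\ell$ and $\KK_{\ell+1}$ are
holomorphic vector bundles.

Write a section of $\KK_{j+1}$ as $\sigma=(a^\alpha,b^\beta)$, where $a^\alpha$
and $b^\beta$ are functions of $(t,u)$ standing for the derivatives of the
coefficients of $\ba$ and $\bb$. Define the Spencer operators by
\[
D_{t_i}\sigma=\bigl(\partial_{t_i}a^\alpha-a^{\alpha+1_i},\
\partial_{t_i}b^\beta\bigr)_{|\alpha|,|\beta|\le j},
\]
and symmetrically for $D_{u_i}$. Here $1_i$ is the $i$th unit multi-index. The
Leibniz rule gives
\[
\partial_{t_i}\bigl(E_{\alpha\beta}(\sigma)\bigr)
=E_{\alpha+1_i,\beta}(\sigma)+E_{\alpha\beta}(D_{t_i}\sigma).
\]
So these operators send sections of $\KK_{j+1}$ to sections of $\KK_j$. Through
$\KK_{\ell+1}\cong\KK_\ell$ they define a connection on $\KK_\ell$. They commute
with each other as maps from $\KK_{\ell+1}$ to $\KK_{\ell-1}$, and $\KK_\ell$
injects into $\KK_{\ell-1}$. Therefore the connection is flat.

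For a flat section, the $a^\alpha$ do not depend on $u$ and are the derivatives
of $a^0$, and likewise for the $b^\beta$. We thus obtain a space of dimension
$\dim\KK_\ell$ of actual operators $\ba(t),\bb(u)$ with $(\ba+\bb)\Theta=0$,
that is,
\begin{equation}\label{calabi}
\langle\ba p(t),q(u)\rangle=-\langle p(t),\bb q(u)\rangle .
\end{equation}
The vectors $p(t)$ span $V$, and the $q(u)$ span $V^*$. By \eqref{calabi}, a
linear relation $\sum c_jp(t^{(j)})=0$ implies $\sum c_j\,\ba p(t^{(j)})=0$.
Hence there is a unique $\xi\in\operatorname{End}(V)$ with $\xi p=\ba p$, and
its transpose satisfies $-\xi^{\mathsf T}q=\bb q$. The linear vector fields
$\xi$ and $-\xi^{\mathsf T}$ are tangent to $\hat X$ and $\hat Y$ along open
sets, and hence everywhere. So $\xi\in\operatorname{Lie}\hat H$. As $\xi$
determines $\ba$ and $\bb$, the lemma follows.
\end{proof}

Fix this $\ell$. Let $\mathcal E_X$ be the span of the functions
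$\partial_t^\alpha(y(p))$ on $U$, for $y\in V^*$ and $|\alpha|\le\ell$. It
contains $1$ and the affine coordinates, so it embeds $U$ in an affine space.
Let $\deg\mathcal E_X$ be the degree of the closure of the image.

\begin{lemma}\label{degE}
We have $\deg\mathcal E_X\lesssim v(X)$.
\end{lemma}

\begin{proof}
Consider the finite map $(y_0:\dots:y_n)$ from the normalization of $X$ to
$\PP^n$. Let $R$ be its ramification divisor and $L$ the divisor of $y_0$. The
fields $\partial/\partial t_i$ are regular on $\PP^n$ and tangent to the
hyperplane at infinity, so the functions in $\mathcal E_X$ have at most simple
poles along $L$. Along a prime divisor of ramification index $r\ge2$, each
$\partial/\partial t_i$ raises the order of a pole by at most $r\le2(r-1)$. Thus
the poles of $\mathcal E_X$ are bounded by $L+2\ell R$.

Pass to a smooth model on which $\mathcal E_X$ defines a base point free system,
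of class $L'$. Restricting to the preimage of a general line and using the
Riemann--Hurwitz formula gives
\[
L'\cdot L^{n-1}\le d+2\ell(2g-2+2d)\lesssim d+g.
\]
The Khovanskii--Teissier inequality for nef classes \cite[\S1.6]{La} now yields
\[
\deg\mathcal E_X=(L')^n\le\frac{(L'\cdot L^{n-1})^n}{(L^n)^{n-1}}\lesssim v(X).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{pair}]
Let $\mathcal P$ be the smooth variety of $\ell$-jets of maps
$\tilde p\colon(\C^n,0)\to\hat X\setminus\{0\}$ that induce a local isomorphism
to the smooth locus of $X$. The jets centered over $U$ form a dense open set
$\mathcal P^\circ$. They can be written uniquely as
\begin{equation}\label{chart}
\tilde p(z)=\lambda(z)\,p(t+\theta(z)),\qquad
\lambda(0)\ne0,\quad\theta(0)=0,\quad\det d\theta(0)\ne0 .
\end{equation}
Define $\mathcal Q$ and $\mathcal Q^\circ$ similarly for $Y$. Then
$\mathcal P^\circ\times\mathcal Q^\circ$ is open in $U\times U'\times\C^b$ for
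some $b\lesssim1$. The morphism
\[
\Phi(\tilde p,\tilde q)=\langle\tilde p(z),\tilde q(w)\rangle
\bmod (z)^{\ell+1}+(w)^{\ell+1}
\]
on $\mathcal P\times\mathcal Q$ is invariant under $\hat H$.

A tangent vector at $(\tilde p,\tilde q)$ is uniquely of the form
$(\ba\tilde p,\bb\tilde q)$ for $\ell$-jets of operators $\ba$ and $\bb$.
Multiplication by units and changes of the coordinates $z$ and $w$ preserve the
ideal above. It follows that $\ker d\Phi\cong\KK_\ell$.

A general point $(\tilde p,\tilde q)$ has trivial stabilizer in $\hat H$.
Indeed, an element of the stabilizer fixes $\tilde p(0)$ and the functionals
$\partial^\beta\tilde q(0)$ for $|\beta|\le n$. By \eqref{nondeg}, these
functionals embed the germ of $\hat X$ at $\tilde p(0)$. So the element fixes
this germ pointwise, and the germ spans $V$.

The orbit of a general point is therefore a copy of $\hat H$ inside a fiber of
$\Phi$. In particular $\dim\hat H\le\dim\KK_\ell\lesssim1$. By Lemma
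\ref{killing} the two dimensions are equal, so the orbit is open in the fiber.
Its components are disjoint, and thus lie in distinct irreducible components of
the fiber. Since the point is general, each of them meets
$\mathcal P^\circ\times\mathcal Q^\circ$. It remains to count the components of
a fiber of $\Phi$ on this open set.

By \eqref{chart}, every coordinate of $\Phi$ lies in
$\mathcal E_X\otimes\mathcal E_Y\otimes\mathcal F$, where $\mathcal F$ is the
space of polynomials of degree at most $2\ell+2$ on $\C^b$. This tensor product
embeds $U\times U'\times\C^b$ as an open subset of a Segre product of degree
\[
\frac{(n+k+b)!}{n!\,k!\,b!}\,(2\ell+2)^b\,\deg\mathcal E_X\,\deg\mathcal E_Y
\lesssim v(X)\,v(Y).
\]
The fiber is open in a linear section of that variety, so B\'ezout's inequality
finishes the proof.
\end{proof}

\subsection{Invariant Varieties Containing $X$}

We will take $Y=W^\dagger$, where $W$ is a component of a suitable $B_s$. To
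bound $v(W)$ we need a version of Lemma \ref{interp} in which the ambient
dimension does not appear. We get one by differentiating a relation among
general linear forms, a device that goes back to Kronecker.

\begin{lemma}\label{project}
For each integer $M>n$ there is a positive integer
$s_0\lesssim d^{1/(M-n)}$ with the following property. Let $s\ge s_0$, and let
$W$ be a union of components of $B_s$, all of dimension $k<M$ and all containing
$X$. Then a general linear section of $W$ of codimension $k$ imposes independent
conditions on forms of degree $Mss_0$.
\end{lemma}

\begin{proof}
Let $s_0$ be the least degree of a nonzero form $F$ such that $F(y)$ vanishes on
$X$, for a general tuple $y=(y_0,\dots,y_M)$ of linear forms. Comparing
$\binom{s+M}{M}$ with the upper bound in \eqref{hilb} gives
$s_0\lesssim d^{1/(M-n)}$. Near a general $y$ we can choose $F$ to depend
holomorphically on $y$. Pick $i$ such that the polynomial
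$\Delta=\partial F/\partial y_i$ is nonzero. By minimality of $s_0$, the form
$\Delta(y)$ does not vanish identically on $X$.

Given $y'\in V^*$, replace $y_i$ by $y_i+\lambda y'$ and differentiate the
relation at $\lambda=0$. We find that $\Delta(y)\,y'$ agrees on $X$ with a form
of degree $s_0$ in $y$. Letting $y'$ run over a basis gives a homogeneous
polynomial map $\psi\colon\C^{M+1}\to V$ of degree $s_0$ such that
\[
\psi(y(x))=\Delta(y(x))\,x
\]
on $\hat X$. These equations have degree $s_0\le s$, so they also hold on the
cone over $B_s$.

Define $Z\subset\PP^M$ by the equations $y(\psi(z))=\Delta(z)z$ and
$f(\psi(z))=0$ for $f\in I_s(X)$. They have degree at most $ss_0$. The maps $y$
and $\psi$ are inverse isomorphisms between $B_s\cap\{\Delta(y)\ne0\}$ and
$Z\cap\{\Delta\ne0\}$.

As $y$ is general, it has no base point on $W$. Hence $k$ general linear
combinations of the $y_i$ cut $W$ transversally in a set $\Gamma$ of $\deg W$
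points. This set avoids the other components of $B_s$. It also avoids
$\{\Delta(y)=0\}$, because each component of $W$ contains $X$. So $y$ maps
$\Gamma$ injectively to isolated points of a linear section of $Z$, and Lemma
\ref{interp} applies. Imposing independent conditions is an open property of
transversal sections, so it holds for a general one.
\end{proof}

\begin{proposition}\label{envelope}
Fix $0<\eta<1$ and let $d$ be large. For every integer $m\ge d^{2\eta}$ there
are an integer $\tau$ with $md^{-\eta}\le\tau\le m$ and a $\Lin(X)$-invariant
union $W=\bigcup W_i$ of components of $B_\tau$, all containing $X$ and all of
the same dimension $k\lesssim1$, such that
\[
\sum_i v(W_i)\le\tau^k\deg W\lesssim h_X(\tau).
\]
\end{proposition}

\begin{proof}
Let $k(s)$ be the largest dimension of a component of $B_s$ containing $X$, and
put $k_0=n+1+\lceil1/\eta\rceil$. For $s\ge d^\eta$ we have $k(s)<k_0$.
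Otherwise \eqref{hilb} and \eqref{same} would give
$s^{k_0}\lesssim h_X(s)\lesssim ds^n\le s^{k_0-1}$, which fails for large $d$.

The function $k(s)$ is non-increasing. Among the $k_0+1$ integers
$\lceil md^{-j\eta/k_0}\rceil$, $0\le j\le k_0$, there are therefore two
consecutive ones $s<\tau$ with $k(s)=k(\tau)=:k$. They satisfy $s\ge d^\eta$ and
$\tau/s\ge\frac12d^{\eta/k_0}$. Let $W$ be the union of the $k$-dimensional
components of $B_\tau$ containing $X$. It is invariant, and its components are
also components of $B_s$.

Apply Lemma \ref{project} with $M=n+\lceil2k_0/\eta\rceil$. Then
$s_0\lesssim d^{\eta/(2k_0)}$. For large $d$ we have $s_0\le s$ and
$b:=Mss_0\le\tau/2$, and a general zero-dimensional section of $W$ imposes
independent conditions in degree $b$.

If $W'$ is a general hyperplane section of $W$, then
$h_W(j)\ge h_W(j-1)+h_{W'}(j)$. Iterating this and using \eqref{same}, we get
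\[
h_X(\tau)=h_W(\tau)\ge\deg W\binom{\tau-b+k}{k}\gtrsim\tau^k\deg W .
\]
In the same way, a general curve section $C$ of $W_i$ has
$h_C(j)\ge(j-b+1)\deg W_i$ for $j\ge b$. If $g_i$ is its geometric genus,
Riemann--Roch on the normalization gives $h_C(j)\le j\deg W_i+1-g_i$ for large
$j$. Hence $g_i\le b\deg W_i$, and
$v(W_i)\le(1+b)^k\deg W_i\le\tau^k\deg W_i$.
\end{proof}

Recall that $e$ is the first degree in which $X$ is a component of $B_e$, and
that $\rho=d/e$.

\begin{corollary}\label{cheap}
Fix $\varepsilon>0$. Then:
\begin{enumerate}
\item $v(X)\lesssim d^{1+\varepsilon}e^n$;
\item there is a finite $\Lin(X)$-invariant set of varieties $W_i\supset X$,
with $\dim W_i\lesssim1$, such that $\sum_iv(W_i)\lesssim d^\varepsilon\rho$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $d$ is bounded, then so is $v(X)$, and in (2) we take $X$ itself. So let $d$
be large, and put $\eta=\min(\varepsilon,1)/(2n+3)$.

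For (1), apply Proposition \ref{envelope} with $m=\lceil ed^{2\eta}\rceil$.
Then $\tau\ge e$, so $W=X$ and $v(X)\lesssim h_X(m)\lesssim dm^n$.

For (2), apply it with $m_0=\lceil d^{2\eta}\rceil$. It suffices to prove that
$h_X(m_0)\lesssim d^\varepsilon\rho$. If $e-1<d^{3\eta}$, then
$h_X(m_0)\lesssim dm_0^n\lesssim\rho\,d^{(2n+3)\eta}$. Otherwise apply the
proposition once more, with $m=e-1$. We obtain $\tau$ with $m_0\le\tau<e$ and
$\tau\gtrsim ed^{-\eta}$, and a union $W$ of dimension $k$. Here $k\ge n+1$,
because $\tau<e$. By \eqref{hilb} and \eqref{same},
\[
h_X(m_0)\lesssim m_0^k\deg W\lesssim\Bigl(\frac{m_0}{\tau}\Bigr)^{k}h_X(\tau)
\lesssim\Bigl(\frac{m_0}{\tau}\Bigr)^{n+1}d\tau^n
\lesssim\rho\,d^{(2n+3)\eta}.\qedhere
\]
\end{proof}

\begin{theorem}\label{bounds}
Fix $\varepsilon>0$. Then:
\begin{enumerate}
\item $\gamma(X)\lesssim d^{n+1+\varepsilon}/\rho^{\,n-1}$;
\item every finite subgroup of $\Lin(X)$ has a diagonalizable subgroup of index
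$\lesssim d^\varepsilon\rho^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the varieties $W_i$ of Corollary \ref{cheap}, applied with
$\varepsilon/2$. They are nondegenerate, since they contain $X$. Let
$G\subset\Lin(X)$ be finite, let $G_1$ be the stabilizer of $W_1$ in $G$, and
put $r=[G:G_1]$. The function $v$ is constant on the orbit of $W_1$, so
$r\,v(W_1)\lesssim d^{\varepsilon/2}\rho$.

For (1), choose $G$ meeting every component of $\Lin(X)$. The group $H$
preserving $X$ and $W_1^\dagger$ satisfies $G_1\subset H\subset\Lin(X)$. By
Theorem \ref{pair},
\[
\gamma(X)\le r\,|\pi_0(H)|\lesssim r\,v(W_1)\,v(X)
\lesssim d^{1+\varepsilon}e^n\rho=d^{n+1+\varepsilon}/\rho^{\,n-1}.
\]

For (2), let $H$ be the group preserving $W_1$ and $W_1^\dagger$. It contains
$G_1$. It is reductive, because its preimage in $\GL(V)$ is closed under taking
adjoints. By Theorem \ref{pair} it has bounded dimension and
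$\lesssim v(W_1)^2$ components. Lemma \ref{jordan}, applied to $G_1\cap H^0$,
gives a subgroup of a torus whose index in $G$ is
$\lesssim r\,v(W_1)^2\lesssim d^\varepsilon\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Choose a finite subgroup meeting every component of $\Lin(X)$, and use it to
define $X^\dagger$. The group preserving $X$ and $X^\dagger$ contains this
subgroup, so it surjects onto $\pi_0(\Lin(X))$. Theorem \ref{pair} gives (1).
Part (2) follows from Theorem \ref{bounds}(2), since $\rho\le d$.
\end{proof}

\section{Proof of the Sharp Bound}\label{s4}

By Theorem \ref{bounds}, a large value of $\gamma(X)$ forces $\rho$ to be small
when $n\ge2$, and then most of the group is diagonalizable. We use this to find
the toric variety in Theorem \ref{full}.

\subsection{Diagonal Subgroups}

Fix coordinates $x_0,\dots,x_N$, and identify the diagonal torus
$T_N\subset\PGL(V)$ with its open orbit. A \emph{character of degree at most
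$m$} is a ratio of two monomials of the same degree, that degree being at most
$m$. For a subgroup $A\subset\Lin(X)$, let $\|A\|$ be the order of its image in
$\pi_0(\Lin(X))$. The next lemma refines the B\'ezout arguments of
\cite{CS,Sz}.

\begin{lemma}\label{diag}
Let $D=T_N\cap\Lin(X)$, and let $A\subset D$ be finite. Then $\|A\|\le de^n$.
If $\|A\|>md^n$ for an integer $m\ge1$, then $D$ is finite, and every
$A$-invariant character of degree at most $m$ is constant on $X$.
\end{lemma}

\begin{proof}
Choose a basis of $I_e(X)$ consisting of eigenvectors for $D$. Let $\Sigma$ be
the set of ratios of two monomials occurring in the same basis element. These
are $D$-invariant characters of degree at most $e$. Their common kernel
$S\supset D$ preserves $B_e$. So $S^0$ preserves the component $X$ of $B_e$,
and $S^0=D^0$.

Put $r=\dim D$. The fibers of the map defined by $\Sigma$ on $X\cap T_N$ are
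finite unions of $D^0$-orbits. We can therefore choose $n-r$ elements of
$\Sigma$ that are algebraically independent on $X$. A general fiber of these
functions has pure dimension $r$ and contains a free $D$-orbit. By B\'ezout's
inequality,
\[
\|A\|\le|\pi_0(D)|\le de^{n-r}.
\]

Now suppose that $\|A\|>md^n$. Then $r=0$. If an $A$-invariant character of
degree at most $m$ were nonconstant on $X$, we could complete it to a
transcendence basis with $n-1$ elements of $\Sigma$. A general fiber of these
$n$ functions would be finite and contain a free $A$-orbit. This would give
$|A|\le dme^{n-1}\le md^n$, a contradiction.
\end{proof}

\subsection{Reduction to the Toric Case}

In this subsection and the next, $X$ satisfies the hypotheses of Theorem
\ref{full}. We fix a finite subgroup $G\subset\Lin(X)$ meeting every component.

\begin{lemma}\label{W}
The group $G$ has a diagonalizable subgroup of index at most $d^{1/4}$.
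Moreover, there is a variety $W\supset X$ of dimension $n+1$ and degree
$\delta\le d^{1/8}$ such that $W=B_\delta$.
\end{lemma}

\begin{proof}
Take $\varepsilon=1/200$. We claim that
$\gamma(X)\lesssim d^{n+1+\varepsilon}/\rho$. For $n\ge2$ this follows from
Theorem \ref{bounds}(1). For $n=1$ and $g\ge2$, Hurwitz's theorem and Corollary
\ref{cheap}(1) give $\gamma(X)\le84(g-1)\lesssim v(X)\lesssim d^{1+\varepsilon}e$.
For $n=1$ and $g=0$, the group $G$ embeds in $\PGL_2(\C)$, so it has a cyclic
subgroup of index at most $12$. A finite cyclic group is diagonalizable, and
Lemma \ref{diag} gives $\gamma(X)\le12de$. This proves the claim.

Hence $\rho\lesssim d^{0.105}$ and $e\gtrsim d^{0.895}$. The first assertion
now follows from Theorem \ref{bounds}(2).

Let $W$ be a component of $B_{e-1}$ containing $X$. Its dimension is at least
$n+1$, and $h_W(e-1)=h_X(e-1)\lesssim de^n$. If $\dim W\ge n+2$, the lower
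bound in \eqref{hilb} gives $e^2\lesssim d$, which is false. So $\dim W=n+1$,
and for $\delta=\deg W$ the same lower bound gives
$\min(\delta,e)\,e^{n+1}\lesssim de^n$. As $e$ is much larger than $\rho$, it
follows that $\delta\lesssim\rho$. For large $d$ we thus have
$\delta\le d^{1/8}<e$. By \eqref{same}, $I_\delta(W)=I_\delta(X)$, and so
$W=B_\delta$.
\end{proof}

In particular, $W$ is invariant under $\Lin(X)$.

\begin{proposition}\label{toric}
In suitable coordinates, $T_N\cap\Lin(X)$ is finite, $G$ normalizes $T_N$, and
$W$ is the closure of a subtorus $T\subset T_N$.
\end{proposition}

\begin{proof}
Let $A\subset G$ be a diagonal subgroup of index at most $d^{1/4}$. For
$\phi\in G$, the group $A_\phi=A\cap\phi A\phi^{-1}$ has index at most
$d^{1/2}$ in $G$. Therefore
\[
\|A_\phi\|\ge d^{n+2/5}>\delta d^n .
\]
By Lemma \ref{diag}, $T_N\cap\Lin(X)$ is finite, and every $A_\phi$-invariant
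character of degree at most $\delta$ is constant on $X$.

Since $X$ is nondegenerate, no $x_i/x_j$ with $i\ne j$ is constant on it. So
none of these characters is $A_\phi$-invariant, and the only fixed points of
$A_\phi$ in $\PP(V)$ are the coordinate points. But
$A_\phi\subset\phi A\phi^{-1}$ also fixes the images of the coordinate points
under $\phi$. Thus $\phi$ permutes the coordinate points and normalizes $T_N$.

The space $I_\delta(X)$ is spanned by eigenvectors for $A$. Any two monomials in
such an eigenvector $f$ are proportional on $X$. Modulo binomials in
$I_\delta(X)$, the form $f$ is therefore a multiple of one monomial. That
multiple is zero, because no monomial vanishes on $X$. So $I_\delta(X)$ is
spanned by binomials, and $W\cap T_N=B_\delta\cap T_N$ is a coset of a closed
subgroup $T$. This subgroup is connected, because $W$ is irreducible. After
rescaling the coordinates, the coset is $T$ itself.
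\end{proof}

\subsection{The Extremal Varieties}

\begin{proof}[Proof of Theorem \ref{full}]
It remains to prove \eqref{sharp} and to treat the case of equality. Let
$\Lambda$ be the character lattice of $T$, which has rank $n+1$. It is
generated by the restrictions of the $x_i/x_0$; let $Q$ be their convex hull.
Write $X\cap T=\{f=0\}$ for an irreducible Laurent polynomial $f$, with Newton
polytope $P$. Let $\Lambda_f\subset\Lambda$ be generated by the differences of
the exponents of $f$.

On a smooth toric model, $Q$ and $P$ define the nef classes of a hyperplane
section and of the closure of $\{f=0\}$. Their intersection numbers are mixed
volumes \cite[\S5.4]{FuT}. With the normalization $\Vol_\Lambda$, this gives
\[
\delta=\Vol_\Lambda(Q),\qquad d=\Vol_\Lambda(P,Q,\dots,Q).
\]

The subgroup of $T$ that multiplies $f$ by scalars is the annihilator of
$\Lambda_f$. It preserves $X$, so it is finite by Proposition \ref{toric}.
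Hence $\Lambda_f$ has finite index and $P$ has dimension $n+1$.

The group $G$ acts faithfully on $T$ by compositions of group automorphisms and
translations. Each element sends $f$ to a monomial multiple of itself. The
translations in $G$ multiply $f$ by scalars, so there are at most
$[\Lambda:\Lambda_f]$ of them. The quotient of $G$ by its translations embeds in
$\GL(\Lambda)$, and it acts faithfully on $P$ by affine maps. It therefore acts
freely on the complete flags of $P$. By Lemma \ref{flags},
\begin{equation}\label{chain}
\begin{aligned}
\gamma(X)\le|G|&\le[\Lambda:\Lambda_f]\cdot\#\{\text{complete flags of }P\}\\
&\le[\Lambda:\Lambda_f]\,(n+2)!\Vol_{\Lambda_f}(P)=(n+2)!\Vol_\Lambda(P).
\end{aligned}
\end{equation}
Minkowski's inequality \cite[Theorem 7.2.1]{Sc} says that
$\Vol_\Lambda(P)\,\delta^n\le d^{n+1}$, with equality exactly when $P$ and $Q$
are homothetic. This proves \eqref{sharp}.

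Suppose that $\delta=1$ and equality holds. Then $W=\PP^{n+1}$, the polytope $Q$
is the standard simplex, and $P$ is a translate of $dQ$. This simplex has
$(n+2)!$ complete flags, so equality in \eqref{chain} forces
$\Vol_{\Lambda_f}(P)=1$. The exponents of $f$ are then just the vertices of $P$.
Thus $X=\{\sum a_ix_i^d=0\}$ with all $a_i\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Curves of geometric genus one are covered by Example \ref{elliptic}. For the
other varieties of large degree, the bound and the case of equality follow from
Theorem \ref{full} and Example \ref{fermat}. For $d<d_0(n)$, Theorem
\ref{general}(1) gives $\gamma(X)\lesssim d^{2n+2}\lesssim1$, which proves the
last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $c$ be the codimension, so that $2\le c\le d-1\le n-2$. We first show that
$e\le d-c+1$. Choose general points $x,z_1,\dots,z_c\in X$. The $z_j$ and the
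tangent space at $x$ span $\PP(V)$. Projection from any $c-1$ of the $z_j$ is an
immersion at $x$, and it maps $X$ onto a hypersurface of degree at most $d-c+1$
that is smooth at the image of $x$. The $c$ cones obtained in this way contain
$X$ and have independent tangent hyperplanes at $x$. So $X$ is a component of
their intersection, as required.

Collins \cite{Co} proved that, for $b\ge71$, every finite subgroup of
$\GL_b(\C)$ has an abelian subgroup of index at most $(b+1)!$. Apply this, with
$b=n+c+1$, to the preimage in $\SL(V)$ of a finite subgroup meeting every
component of $\Lin(X)$. Lemma \ref{diag} then gives
$\gamma(X)\le(n+c+2)!\,d\,(d-c+1)^n$. Therefore
\[
\frac{\gamma(X)}{(n+2)!\,d^{n+1}}\le(2n)^c\Bigl(1-\frac{c-1}{d}\Bigr)^n
<(2n)^{c-2(c-1)}\le1 .\qedhere
\]
\end{proof}

\end{document}
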